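\documentclass{amsart}
\usepackage{amssymb, hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cP}{{\mathcal P}}

\title{Can you hear a manifold from a single point?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A listener stands at one point of an unknown compact Riemannian manifold and is able to emit and perceive sound directionally. In spectral terms, the listener knows the Laplace eigenvalues and the Taylor series of the eigenfunctions at that point. We prove that these data determine both the manifold and the point. This holds for every smooth metric, with no assumption of analyticity, genericity or curvature, and listening for time $2R$ determines the ball of radius $R$. The result answers a question of Wyman and Xi, and it shrinks the observation set in Gel'fand's inverse spectral problem from an open set to a point.

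One omnidirectional clap is enough if only finitely many eigenfunctions vanish at the point. Omnidirectional microphones are enough if they occupy a suitable convergent sequence, or any set of Hausdorff dimension greater than $\dim M-1$. Examples show that this dimension is optimal, that one clap does not always suffice, and that no fixed angular resolution works on all hyperbolic surfaces.
\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a smooth, compact, connected Riemannian manifold of dimension $n\ge2$, with interior $M^\circ$. If $M$ has a boundary, we impose the Dirichlet or the Neumann condition there. Fix a real orthonormal basis of eigenfunctions, $\Delta e_j=-\lambda_j^2e_j$. The sound heard at $x\in M^\circ$ after a clap at $x$ is encoded by the pointwise counting function
\[
N_x(\lambda)=\sum_{\lambda_j\le\lambda}e_j(x)^2 .
\]

Wyman and Xi \cite{WX} asked whether $N_x$ locates $x$ up to isometry when $M$ is known, and proved that it does for a residual set of metrics on any closed manifold. Some such restriction is needed. Dixon, Miah, Safronov, Snyder, Vakaryuk and Wyman \cite{DMS} found a counterexample in a triangle, and Fan, Kong and Xi \cite{FKX} found others on lens spaces and hyperbolic surfaces. The homophonic drums of Buser, Conway, Doyle and Semmler \cite{BCDS} had already shown that $N_x$ need not determine an unknown $M$.

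Animals that echolocate also sense where an echo comes from. In \cite[Section 7.4]{WX}, Wyman and Xi ask whether this extra sense would let a listener recover the manifold and the position together. They leave the precise formulation open. We use the one customary in acoustics, where direction is measured by multipoles. Fix a coordinate chart centered at $x$, and for multi-indices $\alpha,\beta$ put
\begin{align}
N_x^{\alpha\beta}(\lambda)&=\sum_{\lambda_j\le\lambda}\partial^\alpha e_j(x)\,\partial^\beta e_j(x),\label{eq:N}\\
E_x^{\alpha\beta}(t)&=\sum_j\cos(t\lambda_j)\,\partial^\alpha e_j(x)\,\partial^\beta e_j(x).\label{eq:E}
\end{align}
The distribution $E_x^{\alpha\beta}$ is the signal recorded at $x$ by the multipole $\partial^\alpha$ after a pulse is emitted there by the multipole $\partial^\beta$. It carries the same information as $N_x^{\alpha\beta}$, and $N_x^{00}=N_x$.

\begin{question}\label{q:main}
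Do the functions $N_x^{\alpha\beta}$ determine $(M,g,x)$ up to isometry?
\end{question}

This is a form of Gel'fand's inverse spectral problem. Belishev and Kurylev \cite{BK} solved that problem for data given on the whole boundary, using the boundary control method of Belishev \cite{Bel}. It is now known that an open piece of the boundary is enough \cite{KKL}, and so is an open subset of a manifold without boundary \cite{HLOS}. Tzou \cite{Tzou} allows a receiver at a single point for a nonlinear wave equation, with sources ranging over an open set.

In Question \ref{q:main} the sources and the receivers all sit at one point. If $g$ is real analytic, one can sum the Taylor series and return to an open set. If $g$ is only smooth, these series may diverge, and the Taylor series of $g$ at $x$ does not determine $g$ on any neighborhood of $x$. To our knowledge no uniqueness theorem was available in this setting.

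Our main result is that the answer is always yes. Primes refer to a second manifold $(M',g')$ of the same kind, with a point $x'\in M'^\circ$ and a chart centered there. We write $B(x,R)$ for the open metric ball and $B^\circ(x,R)=B(x,R)\cap M^\circ$.

\begin{theorem}\label{thm:main}
Let $\dim M=\dim M'$ and $0<R\le\infty$. Suppose that
\[
E_x^{\alpha\beta}=E_{x'}'^{\,\alpha\beta}\quad\text{on }(-2R,2R)\qquad\text{for all }\alpha,\beta .
\]
Then there is a Riemannian isometry $\Phi$ of $B^\circ(x,R)$ onto $B^\circ(x',R)$ with $\Phi(x)=x'$, whose Taylor series at $x$ in the given charts is the identity. In particular, if $N_x^{\alpha\beta}=N_{x'}'^{\,\alpha\beta}$ for all $\alpha,\beta$, then an isometry of $M$ onto $M'$ takes $x$ to $x'$.
\end{theorem}

Taking $M'=M$, we see that directional echolocation succeeds on every manifold.

\begin{remark}
The time $2R$ is optimal, since by finite propagation speed the data on $(-2R,2R)$ depend only on $B(x,R)$. For the same reason the theorem extends to complete noncompact manifolds, with $E_x^{\alpha\beta}$ defined by differentiating the wave kernel. One applies it to compact domains containing the two balls. The isometries obtained for different $R$ are compatible because they have the same differential at $x$.
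\end{remark}

The listener of \cite{WX} claps only once, which corresponds to $\beta=0$. The next theorem covers that case.

\begin{theorem}\label{thm:clap}
Let $\dim M=\dim M'$ and $k\ge0$. Suppose that the eigenfunctions $e$ on $M$ with $\partial^\beta e(x)=0$ for all $|\beta|\le k$ span a finite-dimensional space. If
\[
N_x^{\alpha\beta}=N_{x'}'^{\,\alpha\beta}\qquad\text{for all $\alpha$ and all }|\beta|\le k,
\]
then an isometry of $M$ onto $M'$ takes $x$ to $x'$.
\end{theorem}

Nothing is assumed about the spectrum of $M'$. If $M$ has simple spectrum, which is the generic situation \cite{Uhl}, the hypothesis holds with $k=0$ at almost every $x$, because nodal sets have measure zero.

One can also dispense with derivatives and charts. Call a set $S\subset M^\circ$ \emph{thick} at $x\in S$ if no nonzero homogeneous polynomial on $T_xM$ vanishes on all the limiting directions along which points of $S\setminus\{x\}$ approach $x$. For instance, if the unit vectors $v_1,v_2,\dots$ are dense in the unit sphere, then $x$ and the points $\exp_x(v_i/i)$, for large $i$, form a set that is thick at $x$.

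\begin{theorem}\label{thm:array}
Let $S\subset M^\circ$ be thick at one of its points. This is automatic if $S$ has Hausdorff dimension greater than $n-1$. Let $\iota:S\to M'^\circ$ be any map such that
\begin{equation}\label{eq:array}
\sum_{\lambda_j\le\lambda}e_j(y)e_j(z)=\sum_{\lambda'_j\le\lambda}e'_j(\iota y)e'_j(\iota z)
\qquad\text{for all }y,z\in S,\ \lambda\ge0 .
\end{equation}
Then $\iota$ is the restriction of an isometry of $M$ onto $M'$.
\end{theorem}

Each of these three theorems has a limit, which the following examples exhibit. Here the charts are normal coordinates.

\begin{theorem}\label{thm:examples}\
\begin{enumerate}
\item[(a)] For every $k$ there is a closed hyperbolic surface with two points, related by no isometry, at which the functions $N^{\alpha\beta}$ agree for all $|\alpha|,|\beta|\le k$.
\item[(b)] For $n\ge3$ there are metrics on $S^n$, arbitrarily $C^\infty$-close to the round one, with two points, related by no isometry, at which all the functions $N^{\alpha0}$ are those of the round sphere.
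\item[(c)] For $n\ge2$ there are non-isometric closed flat $n$-manifolds for which \eqref{eq:array} holds on a closed hypersurface $S$. At corresponding points of $S$ and $\iota(S)$, all the functions $N^{\alpha0}$ agree.
\end{enumerate}
\end{theorem}

The proof of Theorem \ref{thm:main} begins as the boundary control method does. The data determine inner products of waves, and unique continuation shows that these waves fill out balls. We use Tataru's theorem \cite{Tat} for this, together with Lebeau's strong unique continuation theorem \cite{Leb}. The outcome is a unitary operator that intertwines the two Laplacians and the two distance functions $r=d(x,\cdot)$. Recovering distance functions as operators in this way is also Belishev's idea \cite{Bel97}.

The classical method would go on to intersect balls with different centers, and we have only one center. The new step uses the commutator $[\Delta,r]$ in their place. In polar coordinates it forces the unitary to be one fixed operator on the sphere of directions, the same at every radius. That operator can then be read off as $r\to0$, where the Taylor series show that it is the identity.

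\subsection{Structure of the paper}
Section \ref{sec:interp} explains the meaning of the data, and Section \ref{sec:examples} proves Theorem \ref{thm:examples}. In Section \ref{sec:waves} we construct the unitary operator. Section \ref{sec:main} deduces Theorem \ref{thm:main} from a local lemma, whose proof is the commutator argument of Section \ref{sec:lemma}. Theorems \ref{thm:clap} and \ref{thm:array} are proved in Section \ref{sec:less}, and Section \ref{sec:further} lists what remains open.

\section{Physical interpretations}\label{sec:interp}

\subsection{The direction of an echo}
Consider a superposition of plane waves in $\R^n$,
\[
u(y)=\int_{S^{n-1}}e^{i\lambda\omega\cdot y}m(\omega)\,d\omega,
\qquad
\partial^\alpha u(0)=(i\lambda)^{|\alpha|}\int_{S^{n-1}}\omega^\alpha m(\omega)\,d\omega .
\]
The Taylor coefficients of $u$ are the moments of the angular distribution $m$. Knowing them up to order $k$ amounts to knowing $m$ up to spherical harmonics of degree $k$. A first derivative is what two closely spaced ears measure. Thus $|\alpha|$ in \eqref{eq:E} is the angular resolution of the listener, and $|\beta|$ is that of the source.

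\subsection{Diffusion}
Let $H(t,y,z)$ be the heat kernel. Then
\begin{equation}\label{eq:heat}
\partial_y^\alpha\partial_z^\beta H(t,y,z)\big|_{y=z=x}=\int e^{-t\lambda^2}\,dN_x^{\alpha\beta}(\lambda),\qquad t>0 .
\end{equation}
By uniqueness of the Laplace transform, the left side and $N_x^{\alpha\beta}$ determine each other. In the same way, \eqref{eq:array} says that $H(t,y,z)=H'(t,\iota y,\iota z)$ on $S\times S$. So Theorem \ref{thm:array} recovers a manifold from the transition densities of Brownian motion between the terms of one convergent sequence.

\section{Examples and the limits of hearing}\label{sec:examples}

The three examples below prove Theorem \ref{thm:examples}, in reverse order. In each we compare heat kernels and use \eqref{eq:heat}.

\begin{example}[A torus and a Klein bottle]
Let $M$ be the quotient of $\R^2$ by the maps $(y_1,y_2)\mapsto(y_1+2,y_2)$ and $(y_1,y_2)\mapsto(y_1,y_2+1)$. Let $M'$ be the quotient by the first of these and $(y_1,y_2)\mapsto(-y_1,y_2+1)$. A point $z$ of the line $\{y_1=0\}$ has the same orbit under both groups. By the method of images, $H(t,\cdot,z)$ and $H'(t,\cdot,z)$ lift to the same function on $\R^2$. This proves (c) for $n=2$, with $S$ the image of the line. Products with a flat torus give all dimensions. Only one of the two manifolds is orientable, so they are not isometric.
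\end{example}

\begin{example}[A sphere that sounds round]
This example is harmonic about a point, in the sense studied by Gilkey and Park \cite{GP}. Let $h$ be the round metric on $S^{n-1}$, where $n\ge3$. Choose a nonzero field $T$ of trace-free self-adjoint endomorphisms of $TS^{n-1}$, and a small nonzero $\chi\in C_c^\infty(0,\pi/2)$. Put
\[
g=dr^2+\sin^2r\;h_r,\qquad h_r=h(e^{\chi(r)T}\cdot,\cdot),\qquad 0<r<\pi .
\]
All the $h_r$ have the same volume form, so $\Delta_g$ acts on functions of $r$ exactly as the round Laplacian does. The heat kernel of $g$ issued from either pole is therefore the round one, and so are all the functions $N^{\alpha0}$ at both poles.

The ball of radius $\pi/2$ about the pole $r=\pi$ has constant curvature $1$. The ball of the same radius about the pole $r=0$ does not, since otherwise $h_r$ would equal $h$ for all $r<\pi/2$. This proves (b). In particular, echolocation by $N_x$ can fail on a simply connected manifold of positive curvature.
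\end{example}

\begin{example}[Hyperbolic surfaces]
We use a covering construction in the manner of Sunada \cite{Sun} and of \cite{FKX}. Choose a prime $p>2k+1$, let $F=\F_{p^4}$, and let $c$ generate $F^\times$, which has order $m=p^4-1$. Let $G$ be the group of affine transformations of $F$ as a vector space over $\F_p$. It contains the translations $F$ and the multiplications $F^\times$. Consider the two groups of translations
\[
H_1=\F_{p^2},\qquad H_2=\F_p+\F_p\,c .
\]
Both are planes over $\F_p$, so they are conjugate in $G$. The first is invariant under multiplication by $\F_{p^2}^\times$. The second is not, since it contains $1$ and differs from $\F_{p^2}$.

For large $N$, take a cocompact Fuchsian group
\[
\Gamma=\Big\langle a_1,b_1,\dots,a_N,b_N,u,v\ \Big|\ \prod_i[a_i,b_i]\,uv=u^m=v^m=1\Big\rangle,
\]
in which $u$ is the rotation by $2\pi/m$ about a point $o\in\HH^2$. Define a surjection $\phi:\Gamma\to G$ by sending the $a_i$ to generators of $G$, the $b_i$ to $1$, $u$ to $c$, and $v$ to $c^{-1}$. A nontrivial torsion element of $\Gamma$ is conjugate to a power of $u$ or $v$, so its image is not a translation. Hence the groups $\Gamma_i=\phi^{-1}(H_i)$ are torsion free. They are conjugate in $\Gamma$, so $M_i=\Gamma_i\backslash\HH^2$ are two copies of one closed hyperbolic surface. Let $x_i\in M_i$ be the image of $o$.

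The group $G$ acts on $X=\ker\phi\backslash\HH^2$. In a complex normal coordinate centered at $o$, an element $b\in F^\times$ acts by multiplication by $\zeta(b)$, where $\zeta:F^\times\to\C^\times$ is an injective character. If $K$ is the heat kernel of $X$, then that of $M_i$ is
\[
\sum_{h\in H_i}K(t,y,\tau_hz),
\]
where $\tau_h\in G$ is translation by $h$.

Fix $t$ and a monomial $y^{i_1}\bar y^{i_2}z^{j_1}\bar z^{j_2}$ with $i_1+i_2\le k$ and $j_1+j_2\le k$. Put $\ell=i_1-i_2+j_1-j_2$, and let $\kappa(h)$ be the coefficient of this monomial in the Taylor series of $K(t,y,\tau_hz)$. Since $\tau_{bh}=b\tau_hb^{-1}$,
\[
\kappa(bh)=\zeta(b)^{-\ell}\kappa(h),\qquad b\in F^\times .
\]
If $\ell=0$, then $\kappa$ is constant on $F\setminus\{0\}$, and $\sum_{H_i}\kappa=\kappa(0)+(p^2-1)\kappa(1)$. If $\ell\ne0$, then $\zeta^\ell$ is nontrivial on $\F_p^\times$, because $|\ell|\le2k<p-1$. As $H_i$ is invariant under $\F_p^\times$, we get $\sum_{H_i}\kappa=0$. In both cases the sum does not depend on $i$. So the functions $N^{\alpha\beta}$ with $|\alpha|,|\beta|\le k$ agree at $x_1$ and $x_2$.

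It remains to distinguish the two points. The rotation $u^{p^2+1}$ maps to a generator of $\F_{p^2}^\times$. It therefore normalizes $\Gamma_1$, and gives an isometry of $M_1$ that rotates about $x_1$ by $2\pi/(p^2-1)$. If $(M_1,x_1)$ and $(M_2,x_2)$ were isometric, $M_2$ would have such a rotation about $x_2$. Its lift fixing $o$ would be $u^{\pm(p^2+1)}$ and would normalize $\Gamma_2$. Then $H_2$ would be invariant under $\F_{p^2}^\times$, which is false. This proves (a).
\end{example}

\section{Waves from a point}\label{sec:waves}

\subsection{Unique continuation}
A smooth function is \emph{flat} at a point if its Taylor series there is zero. We use three known theorems.
\begin{itemize}
\item[(A)] (Aronszajn \cite{Aro}.) An eigenfunction of $\Delta$ that is flat at an interior point vanishes identically.
\item[(L)] (Lebeau \cite{Leb}; see also Vessella \cite{Ves}.) Let $u$ be a smooth solution of $\partial_t^2u=\Delta u$ on $(-T,T)\times M^\circ$. If $u$ is flat at every point of the segment $(-T,T)\times\{x\}$, then $u$ vanishes in a neighborhood of that segment.
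\item[(T)] (Tataru \cite{Tat}; see \cite{KKL,LL} for the global form.) If such a solution vanishes in a neighborhood of $(-T,T)\times\{x\}$, then $u(0,\cdot)=0$ on $B^\circ(x,T)$.
\end{itemize}

\subsection{Multipoles}
All function spaces are real. Put $P=\sqrt{-\Delta}$ and $B_r=B(x,r)$, and regard $L^2(B_r)$ as a subspace of $L^2(M)$. Let $\cA$ be the space of \emph{multipoles} at $x$, that is, of finite sums
\[
a(f)=\sum_\alpha c_\alpha\,\partial^\alpha f(x).
\]
The charts identify the multipoles at $x$ with those at $x'$.

The eigenfunction expansion of any $f\in C_c^\infty(M^\circ)$ converges in $C^\infty(M)$. Two consequences will be used repeatedly. First, the eigenfunctions separate each interior point from every other point of $M$. Second,
\begin{equation}\label{eq:cofinite}
a\in\cA\ \text{ and }\ a(e_j)=0\text{ for all but finitely many }j\quad\Longrightarrow\quad a=0 .
\end{equation}
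Indeed, such an $a$ is given by integration against a smooth function, and it is supported at a point.

Let $\cP_r$ be the space of real even Schwartz functions on $\R$ whose Fourier transform has compact support in $(-r,r)$. It contains strictly positive functions, such as $\varphi^2*\varphi^2$ for $0\ne\varphi\in\cP_{r/2}$. For $\psi\in\cP_r$ and $a\in\cA$ define the wave
\[
\psi(P)a=\sum_j\psi(\lambda_j)\,a(e_j)\,e_j\in C^\infty(M).
\]
It satisfies $\langle\psi(P)a,f\rangle=a(\psi(P)f)$ for $f\in L^2(M)$. Since
\begin{equation}\label{eq:fourier}
\psi(P)=\frac1{2\pi}\int\widehat\psi(t)\cos(tP)\,dt,
\end{equation}
finite propagation speed shows that $\psi(P)a$ is supported in $B_r$. We fix $\varphi\in\cP_1$ with $\varphi(0)=1$, and write $\varphi_\varepsilon(\lambda)=\varphi(\varepsilon\lambda)$.

\begin{lemma}\label{lem:dense}
The waves $\psi(P)a$, with $\psi\in\cP_r$ and $a\in\cA$, span a dense subspace of $L^2(B_r)$.
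\end{lemma}

\begin{proof}
Let $f\in L^2(B_r)$ be orthogonal to all of them. The function $u(t)=\cos(tP)\varphi_\varepsilon(P)f$ is a smooth solution of the wave equation. For $|t|<r-\varepsilon$, the function $\cos(t\lambda)\varphi_\varepsilon(\lambda)$ belongs to $\cP_r$, and so $a(u(t))=0$ for every $a\in\cA$. Differentiating in $t$, we see that $u$ is flat along $(-r+\varepsilon,r-\varepsilon)\times\{x\}$. By (L) and (T), $\varphi_\varepsilon(P)f=0$ on $B_{r-\varepsilon}$. Letting $\varepsilon\to0$ gives $f=0$.
\end{proof}

\subsection{Transplantation}

\begin{definition}
A \emph{transplantation of radius $R$} from $(M,x)$ to $(M',x')$ is a unitary map $U:L^2(B_R)\to L^2(B'_R)$ such that
\[
U\psi(P)a=\psi(P')a\qquad\text{for all }\psi\in\cP_R,\ a\in\cA .
\]
\end{definition}

\begin{lemma}\label{lem:exists}
Under the hypothesis of Theorem \ref{thm:main}, a transplantation of radius $R$ exists.
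\end{lemma}

\begin{proof}
For $\psi_1,\psi_2\in\cP_R$ we have
\[
\langle\psi_1(P)\partial^\alpha,\psi_2(P)\partial^\beta\rangle
=\frac1{2\pi}\int\widehat{\psi_1\psi_2}(t)\,E_x^{\alpha\beta}(t)\,dt ,
\]
and $\psi_1\psi_2\in\cP_{2R}$. Corresponding waves on $M$ and $M'$ therefore have the same inner products. So the rule $\psi(P)a\mapsto\psi(P')a$ defines a linear isometry between their spans. These spans are dense by Lemma \ref{lem:dense}.
\end{proof}

\begin{lemma}\label{lem:props}
Let $U$ be a transplantation of radius $R$, and let $0<r<R$.
\begin{enumerate}
\item[(i)] $UL^2(B_r)=L^2(B'_r)$. For every bounded Borel function $\chi$, the map $U$ intertwines multiplication by $\chi(d(x,\cdot))$ with multiplication by $\chi(d'(x',\cdot))$.
\item[(ii)] If $f\in L^2(B_r)$ and $\psi\in\cP_{R-r}$, then $U\psi(P)f=\psi(P')Uf$.
\item[(iii)] If $f\in C_c^\infty(B_r\cap M^\circ)$, then $Uf$ is smooth and $U\Delta f=\Delta'Uf$. Moreover, $Uf$ has the same Taylor series at $x'$ as $f$ has at $x$.
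\item[(iv)] The identification of $T_xM$ with $T_{x'}M'$ given by the charts is an isometry.
\end{enumerate}
\end{lemma}

\begin{proof}
The first claim of (i) is immediate from Lemma \ref{lem:dense}. It says that $U$ intertwines the spectral projections of the two distance functions, which gives the second claim.

Next, for $|t|<R-r$,
\begin{equation}\label{eq:cos}
U\cos(tP)f=\cos(tP')Uf,\qquad f\in L^2(B_r).
\end{equation}
When $f=\psi(P)a$ with $\psi\in\cP_r$, this holds because $\cos(t\lambda)\psi(\lambda)\in\cP_R$. The general case follows by density. Now (ii) follows from \eqref{eq:fourier}.

By the spectral theorem, $f$ lies in the domain of $\Delta$ exactly when $2t^{-2}(\cos(tP)f-f)$ converges in $L^2$ as $t\to0$, and the limit is then $\Delta f$. For $f$ as in (iii), equation \eqref{eq:cos} thus gives $U\Delta f=\Delta'Uf$. By iteration, $Uf$ lies in the domain of every power of $\Delta'$. It is therefore smooth, and $\varphi_\varepsilon(P')Uf\to Uf$ in $C^\infty$. For $a\in\cA$,
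\[
a(Uf)=\lim_{\varepsilon\to0}\langle\varphi_\varepsilon(P')a,Uf\rangle
=\lim_{\varepsilon\to0}\langle\varphi_\varepsilon(P)a,f\rangle=a(f).
\]
This proves (iii).

Finally, take $f=y_iy_j$ near $x$ in the chart. By (iii),
\[
2g^{ij}(x)=\Delta f(x)=\Delta'Uf(x')=2g'^{ij}(x'),
\]
which is (iv).
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

For an interior point $y$, let $\rho(y)$ be the supremum of those $\rho$ for which $\exp_y$ maps the ball of radius $\rho$ in $T_yM$ diffeomorphically onto $B(y,\rho)\subset M^\circ$. The function $\rho$ is bounded below on compact subsets of $M^\circ$.

The heart of the proof is the following lemma, which we prove in Section \ref{sec:lemma}.

\begin{lemma}\label{lem:local}
Let $U$ be a transplantation of radius $R$ from $(M,x)$ to $(M',x')$, and let $0<\rho<\min(R,\rho(x),\rho'(x'))$. Then $\phi=\exp_{x'}\circ\exp_x^{-1}$ is an isometry of $B_\rho$ onto $B'_\rho$, and
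\[
Uf=f\circ\phi^{-1}\qquad\text{for all }f\in L^2(B_\rho).
\]
\end{lemma}

We now spread this conclusion over the whole ball. Let $U$ be the transplantation given by Lemma \ref{lem:exists}. Call $y\in B^\circ(x,R)$ \emph{good} if there is an isometry $\phi$ from a neighborhood $O$ of $y$ onto an open subset of $B^\circ(x',R)$ such that $Uf=f\circ\phi^{-1}$ for all $f\in L^2(O)$.

The set $\mathcal G$ of good points is open, and it contains $x$ by Lemma \ref{lem:local}. The point $\phi(y)$ is determined by the supports of the functions $Uf$. Hence the maps $\phi$ fit together into a local isometry $\Phi:\mathcal G\to B^\circ(x',R)$. It is injective, because $U$ preserves orthogonality.

\subsection{Moving the listener}
Let $y\in\mathcal G$, and put $s=R-d(x,y)$. Take any chart at $y$, and carry it to $\Phi(y)$ by $\Phi$. We claim that $U$ restricts to a transplantation of radius $s$ from $(M,y)$ to $(M',\Phi(y))$.

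Let $a$ be a multipole at $y$, and let $\psi\in\cP_s$. Choose $\varepsilon>0$ so small that $\psi\in\cP_{s-\varepsilon}$ and $B(y,\varepsilon)\subset O$. Mollify $a$ to get functions $f_i\in C_c^\infty(B(y,\varepsilon))$ that converge to $a$ in a fixed negative Sobolev space. They lie in $L^2(B_{d(x,y)+\varepsilon})$, so Lemma \ref{lem:props}(ii) gives
\[
U\psi(P)f_i=\psi(P')(f_i\circ\Phi^{-1}).
\]
In the limit, $U\psi(P)a=\psi(P')a$. By Lemma \ref{lem:dense} at $y$ and at $\Phi(y)$, the map $U$ sends $L^2(B(y,s))$ onto $L^2(B(\Phi(y),s))$. This proves the claim.

By Lemma \ref{lem:props}(i), $d'(x',\Phi(y))=d(x,y)$, so $B(\Phi(y),s)\subset B(x',R)$. Applying Lemma \ref{lem:local} at $y$, we conclude that
\begin{equation}\label{eq:step}
B\big(y,\ \min\{R-d(x,y),\,\rho(y),\,\rho'(\Phi(y))\}\big)\subset\mathcal G\qquad\text{for every }y\in\mathcal G .
\end{equation}

\subsection{Staying away from the boundary}
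Suppose that good points $y_i$ converge to $y\in B^\circ(x,R)$. After passing to a subsequence, $\Phi(y_i)\to y'\in M'$. We show that $y'$ is an interior point.

Fix $0<s<R-d(x,y)$ and a strictly positive $\psi\in\cP_s$. For $z\in M$, let $a_0$ be evaluation at $z$, and let $a_1,\dots,a_n$ be the derivatives at $z$ along an orthonormal frame. Let $D(z)$ be the Gram determinant of $\psi(P)a_0,\dots,\psi(P)a_n$. It does not depend on the frame, and it is continuous on $M$. It is positive on $M^\circ$ by \eqref{eq:cofinite}. It vanishes on $\partial M$, where either evaluation or the normal derivative annihilates every eigenfunction.

By the claim of the previous subsection, $D'(\Phi(y_i))=D(y_i)$ for large $i$. Hence $D'(y')=D(y)>0$, and so $y'\in M'^\circ$.

\subsection{Conclusion}
The radii in \eqref{eq:step} at the points $y_i$ are now bounded below, so $y$ is good. Thus $\mathcal G$ is open and closed in $B^\circ(x,R)$. This set is connected, since a path from $x$ of length less than $R$ can be pushed into the interior while keeping its length below $R$. Therefore $\mathcal G=B^\circ(x,R)$.

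The same argument for $U^{-1}$ produces an inverse of $\Phi$. Applying Lemma \ref{lem:props}(iii) to the coordinate functions, cut off near $x$, shows that the Taylor series of $\Phi$ at $x$ is the identity.

When $R=\infty$, we have obtained an isometry of $M^\circ$ onto $M'^\circ$. It extends to the metric completions $M$ and $M'$. The extension preserves the distance to the boundary and the geodesics normal to it, so it is smooth in boundary normal coordinates. \qed

\section{Proof of Lemma \ref{lem:local}}\label{sec:lemma}

\subsection{Polar coordinates}
By Lemma \ref{lem:props}(iv), we may use the same normal coordinates $y=r\omega$ on $B_\rho$ and $B'_\rho$, with $0\le r<\rho$ and $\omega\in S^{n-1}$. In these coordinates $\phi$ is the identity. Write
\[
g=dr^2+h_r,\qquad dV_g=J(r,\omega)\,dr\,d\omega,
\]
and likewise for $g'$. As $r\to0$, both $r^{1-n}J$ and $r^{1-n}J'$ tend to $1$ uniformly in $\omega$.

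We have $\Delta=\partial_r^2+J^{-1}(\partial_rJ)\partial_r+\Delta_{h_r}$. Conjugating by $J^{1/2}$ removes the first radial derivative:
\begin{equation}\label{eq:polar}
J^{1/2}\Delta J^{-1/2}=\partial_r^2+A(r),\qquad
A(r)=J^{1/2}\Delta_{h_r}J^{-1/2}-J^{-1/2}\,\partial_r^2(J^{1/2}).
\end{equation}
For each $r$, the operator $A(r)$ acts on $S^{n-1}$, and its second-order part determines $h_r$.

Put
\[
V=J'^{1/2}\,U\,J^{-1/2}.
\]
By Lemma \ref{lem:props}(i), this is a unitary operator on $L^2((0,\rho)\times S^{n-1},dr\,d\omega)$ that commutes with multiplication by bounded functions of $r$. In particular, it sends a function supported in $[r_1,r_2]\times S^{n-1}$ to another such function. By Lemma \ref{lem:props}(iii), it therefore preserves $\mathcal D=C_c^\infty((0,\rho)\times S^{n-1})$, and
\begin{equation}\label{eq:intertwine}
V\big(\partial_r^2+A(r)\big)=\big(\partial_r^2+A'(r)\big)V\qquad\text{on }\mathcal D .
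\end{equation}

\subsection{The operator does not depend on the radius}
Neither $A(r)$ nor $A'(r)$ differentiates in $r$, so
\[
[\partial_r^2+A(r),\,r]=2\partial_r=[\partial_r^2+A'(r),\,r].
\]
Since $V$ commutes with $r$, equation \eqref{eq:intertwine} gives
\[
V\partial_r=\partial_rV\qquad\text{on }\mathcal D .
\]

Let $Y\in C^\infty(S^{n-1})$. Let $I$ be an open interval with closure in $(0,\rho)$, and choose $\chi_1\in C_c^\infty(0,\rho)$ equal to $1$ on $I$. Then
\[
\partial_rV(\chi_1Y)=V\big((\partial_r\chi_1)Y\big)=0\qquad\text{on }I\times S^{n-1}.
\]
So $V(\chi_1Y)$ is a function of $\omega$ alone there, which we call $V_0Y$. For $\chi\in C_c^\infty(I)$ we obtain
\begin{equation}\label{eq:tensor}
V(\chi Y)=\chi\,V(\chi_1Y)=\chi\,V_0Y .
\end{equation}
This formula shows that $V_0Y$ does not depend on $\chi_1$ or $I$, since any two such intervals lie in a third. It also shows that $V_0$ extends to a linear isometry of $L^2(S^{n-1})$. The products $\chi Y$ span a dense subspace, so for every $F\in L^2((0,\rho)\times S^{n-1})$,
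\begin{equation}\label{eq:fiber}
(VF)(r,\cdot)=V_0\big(F(r,\cdot)\big)\qquad\text{for almost every }r .
\end{equation}

\subsection{Reading off the operator at the center}
Let $q$ be a homogeneous polynomial of degree $\ell$, and choose $f\in C_c^\infty(B_\rho)$ equal to $q(y)$ near $0$. By Lemma \ref{lem:props}(iii), $Uf$ is smooth and has the same Taylor series as $f$ in the original charts. The lowest-order term of a Taylor series is a well-defined polynomial on the tangent space. Hence, in normal coordinates,
\[
Uf(r\omega)=r^\ell q(\omega)+O(r^{\ell+1}).
\]

Apply \eqref{eq:fiber} to $F=J^{1/2}f$. Both sides are continuous in $r>0$, so the identity holds for every such $r$. Dividing by $r^{\ell+(n-1)/2}$, we get, for small $r$,
\[
\big(r^{1-n}J'(r,\cdot)\big)^{1/2}\big(q+O(r)\big)=V_0\Big(\big(r^{1-n}J(r,\cdot)\big)^{1/2}q\Big).
\]
Let $r\to0$. Since $V_0$ is bounded, we find that $V_0q=q$ on $S^{n-1}$. Homogeneous polynomials span a dense subspace of $L^2(S^{n-1})$. Therefore $V_0$ is the identity, and so is $V$.

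Now \eqref{eq:intertwine} says that $A(r)=A'(r)$ for $0<r<\rho$. Comparing second-order parts in \eqref{eq:polar} gives $h_r=h_r'$. Thus $g=g'$ in normal coordinates, $J=J'$, and $U$ is the identity on $L^2(B_\rho)$. \qed

\section{Hearing with less}\label{sec:less}

\subsection{Proof of Theorem \ref{thm:clap}}
We show that the given data determine all the remaining $N_x^{\alpha\beta}$.

\emph{Pairing the eigenfunctions.} For $\lambda\ge0$ and $|\beta|\le k$, put
\[
w_\beta=\sum_{\lambda_j=\lambda}\partial^\beta e_j(x)\,e_j ,
\]
and define $w'_\beta$ in the same way on $M'$. The number $\partial^\alpha w_\beta(x)$ is the jump of $N_x^{\alpha\beta}$ at $\lambda$, and $\langle w_\beta,w_\gamma\rangle=\partial^\gamma w_\beta(x)$. So $w_\beta\mapsto w'_\beta$ extends to an isometry between the two spans that preserves Taylor series. The orthogonal complement of the span of the $w_\beta$ in the eigenspace consists of the eigenfunctions whose derivatives of order at most $k$ vanish at $x$.

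We may thus choose the two eigenbases so that all but finitely many basis elements on $M$ are paired with distinct basis elements on $M'$. Paired elements have the same eigenvalue and the same Taylor series. At this stage there may be infinitely many unpaired elements on $M'$.

\emph{The Taylor series of the metric.} By \eqref{eq:cofinite}, no nonzero multipole annihilates all the paired eigenfunctions on $M$. Hence every finite jet at $x$ is the jet of a finite combination $f$ of them. Let $f'$ be the corresponding combination on $M'$. Then $f$ and $f'$ have the same Taylor series, and so do $\Delta f$ and $\Delta'f'$. It follows that $\Delta$ and $\Delta'$ act in the same way on formal power series. Therefore $g$ and $g'$ have the same Taylor series.

\emph{The unpaired eigenfunctions.} At an interior point, each derivative \eqref{eq:heat} of the heat kernel has a complete asymptotic expansion as $t\to0$, whose coefficients are determined by the Taylor series of the metric at that point \cite[Chapter 2]{BGV}. So for every $a\in\cA$,
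\[
\sum_je^{-t\lambda_j^2}a(e_j)^2-\sum_je^{-t\lambda_j'^2}a(e'_j)^2=O(t^\infty).
\]
The paired terms cancel. Let $\mu$ be the sum of $a(e_j)^2\delta_{\lambda_j^2}$ over the unpaired basis elements on $M$, and define $\mu'$ likewise. These are positive measures, $\mu$ has finite support, and
\[
\int e^{-ts}\,d\mu'(s)=\int e^{-ts}\,d\mu(s)+O(t^\infty).
\]
Letting $t\to0$ shows that they have the same total mass. The binomial theorem then gives, for every integer $\ell\ge0$,
\[
\int\Big(\frac{1-e^{-ts}}t\Big)^\ell d\mu'(s)=\int\Big(\frac{1-e^{-ts}}t\Big)^\ell d\mu(s)+O(t^\infty).
\]
By monotone convergence, $\mu$ and $\mu'$ have the same moments.

Let $Q$ be a polynomial whose zero set is the support of $\mu$. Then $\int Q^2\,d\mu'=0$, so $\mu'$ is carried by the same finite set. Equality of moments now gives $\mu'=\mu$. By polarization in $a$, all the functions $N^{\alpha\beta}$ agree, and Theorem \ref{thm:main} applies. \qed

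\subsection{Thick sets}
If $S$ is thick at $x$, then a smooth function that vanishes on $S$ near $x$ is flat at $x$. Otherwise the lowest-order term of its Taylor series would vanish on all the limiting directions of $S$. By (A), no nonzero eigenfunction vanishes on $S$.

\begin{lemma}\label{lem:thick}
A set $S\subset M^\circ$ of Hausdorff dimension greater than $n-1$ is thick at one of its points.
\end{lemma}

\begin{proof}
We may assume that $S$ is a bounded subset of a chart and that $\mathcal H^s(S)>0$ for some $s>n-1$. The upper density theorem for the Hausdorff content $\mathcal H^s_\infty$ \cite[2.10.19]{Fed} gives a point $x\in S$ with
\[
\limsup_{r\to0}\,r^{-s}\,\mathcal H^s_\infty\big(S\cap B(x,r)\big)>0 .
\]
Suppose that a nonzero homogeneous polynomial vanishes on all the limiting directions of $S$ at $x$. Let $Z$ consist of the origin and the zeros of this polynomial in the closed unit ball. Then $Z$ is compact and $\mathcal H^s(Z)=0$. For small $r$, the set $r^{-1}(S\cap B(x,r)-x)$ lies in any prescribed neighborhood of $Z$. Its content therefore tends to zero, which is a contradiction.
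\end{proof}

\subsection{Proof of Theorem \ref{thm:array}}
Let $S$ be thick at $x$, and put $x'=\iota x$. Since $H(t,x,x)=H'(t,x',x')$ and $H(t,x,x)\sim(4\pi t)^{-n/2}$, the two manifolds have the same dimension.

Fix $\lambda$. As $y$ ranges over $S$, the vectors $(e_j(y))_{\lambda_j=\lambda}$ span their ambient space, because no nonzero eigenfunction vanishes on $S$. By \eqref{eq:array}, the vectors $(e'_j(\iota y))_{\lambda'_j=\lambda}$ have the same inner products. After an orthogonal change of basis in each eigenspace of $M'$, every $e_j$ thus has a partner $\tilde e_j$ in the basis on $M'$, with the same eigenvalue and with
\[
\tilde e_j\circ\iota=e_j\quad\text{on }S .
\]
All the other basis elements on $M'$ vanish on $\iota(S)$.

In particular, if $e'$ is any eigenfunction on $M'$, then $e'\circ\iota$ is the restriction to $S$ of a smooth function on $M$. Since $M'$ is compact and its eigenfunctions separate $x'$ from every other point, $\iota$ is continuous at $x$. By \eqref{eq:cofinite}, some $n$ eigenfunctions on $M'$ form a chart near $x'$. It follows that
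\[
d'(\iota y,x')\le C\,d(y,x)\qquad\text{for $y\in S$ near }x .
\]

Now choose $n$ of the $e_j$ that form a chart $F$ near $x$. Let $F'$ be the map formed by their partners, so that $F'\circ\iota=F$ on $S$. Let $v$ be a limiting direction of $S$ at $x$. By the last inequality, the quotients $(\iota y-x')/|y-x|$ converge, along a subsequence of the points defining $v$, to a vector $v'$. This vector satisfies $dF'(v')=dF(v)$. The directions $v$ span $T_xM$, by thickness. Hence $dF'$ is surjective at $x'$, and $F'$ is a chart near $x'$.

Center these two charts at $x$ and $x'$. In them, $\iota$ is the identity on $S$ near $x$. By thickness, $e_j$ and $\tilde e_j$ have the same Taylor series. A basis element on $M'$ without a partner would be flat at $x'$, so by (A) there is none. Thus all the functions $N^{\alpha\beta}$ agree.

Theorem \ref{thm:main} gives an isometry $\Phi:M\to M'$ whose Taylor series at $x$ is the identity. The function $\tilde e_j\circ\Phi-e_j$ solves the eigenvalue equation and is flat at $x$, so it vanishes. For $y\in S$ we obtain $\tilde e_j(\Phi y)=e_j(y)=\tilde e_j(\iota y)$ for every $j$. Therefore $\Phi y=\iota y$. \qed

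\medskip

Wang, Wyman and Xi \cite{WWX} proved that the functions $N_y$, known at all points $y$, determine the metric when the spectrum is simple. To determine the isometry class, it is enough to know them along one sequence.

\begin{corollary}
Let $g$ and $g'$ be metrics on $M$ with simple spectra, and let $S\subset M^\circ$ be thick at one of its points. If $N_y=N'_y$ for all $y\in S$, then $g$ and $g'$ are isometric.
\end{corollary}

\begin{proof}
No eigenfunction of either metric vanishes on $S$, so the two spectra agree and $e_j^2=e_j'^2$ on $S$. At a point where $S$ is thick, $(e_j-e'_j)(e_j+e'_j)$ is then flat. Formal power series form an integral domain, so the Taylor series of $e_j$ and $e'_j$ agree up to sign. Now apply Theorem \ref{thm:main}, using one chart for both metrics.
\end{proof}

\section{Further directions}\label{sec:further}

\subsection{Finitely many claps}
Theorem \ref{thm:clap} needs a hypothesis on the eigenfunctions, and Theorem \ref{thm:examples} shows that it cannot be dropped when $k=0$. We do not know whether it can be dropped for some larger $k$.

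\begin{question}
Is there a number $k$, depending only on the dimension, such that the functions $N_x^{\alpha\beta}$ with $|\beta|\le k$ and $\alpha$ arbitrary determine every $(M,g,x)$?
\end{question}

Our proof does not reach this question, since Lemma \ref{lem:dense} uses sources of all orders.

\subsection{Finite resolution on a known manifold}
The hyperbolic surfaces of Section \ref{sec:examples} depend on $k$. They leave open the following directional version of the last question in \cite{WX}.

\begin{question}
Given a smooth manifold $(M,g)$, is there a number $k$ such that the functions $N_x^{\alpha\beta}$ with $|\alpha|,|\beta|\le k$, in normal coordinates, locate every point up to isometry?
\end{question}

By Theorem \ref{thm:main} and compactness of the orthonormal frame bundle, a finite $k$ locates every point of a closed manifold to within any prescribed error. Making the error zero seems to require an infinitesimal form of Lemma \ref{lem:local}.

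\subsection{A listener on the boundary}
One may ask whether the Taylor series of the eigenfunctions at a single boundary point determine the manifold. Strong unique continuation is available there \cite{Ves}. The obstacle is that the distance from a boundary point need not be smooth on any punctured neighborhood of it, so the polar coordinates of Section \ref{sec:lemma} are lost.

\end{document}
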